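\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand*{\f}[1]{\mathfrak{#1}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\sS}{\mathsf{S}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{es}[thm]{Example}

\title{The structure of homogeneous SKT manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

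\begin{document}

\begin{abstract}
We prove that a simply connected complex manifold carries a homogeneous SKT metric if and only if it is the product of a homogeneous bounded domain, a flag manifold and a Samelson space. This is the SKT counterpart of the theorem of Dorfmeister and Nakajima on homogeneous K\"ahler manifolds. We deduce a structure theorem for arbitrary SKT Lie algebras. We also show that a compact SKT quotient of a Lie group, with invariant complex structure and vanishing first Bott--Chern class, is finitely covered by a nilmanifold of step at most $2$.
\end{abstract}

\maketitle

\section{Introduction}

Homogeneous K\"ahler manifolds are assembled from three kinds of spaces: homogeneous bounded domains, flag manifolds and flat spaces. More precisely, each of them is a holomorphic fibre bundle over a homogeneous bounded domain, and the fibre is the product of a flag manifold and a flat space. This is the \emph{fundamental conjecture} of Vinberg and Gindikin \cite{VG67}, which was proved twenty years later by Dorfmeister and Nakajima \cite{DN88}. It is natural to ask whether such a description survives when the K\"ahler condition $d\omega=0$ is weakened to $dd^c\omega=0$. Hermitian metrics satisfying the latter equation are called \emph{SKT} or \emph{pluriclosed}.

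So far, homogeneous SKT metrics have been understood under restrictions on the transitive group. The compact case was treated by Fino, Grantcharov and Vezzoni \cite{FGV19}, see also \cite{Lau26}. Nilpotent SKT Lie algebras have step at most $2$, by work of Enrietti, Fino and Vezzoni \cite{EFV12} and of Arroyo and Nicolini \cite{AN22}. Kwong \cite{Kwo26a} settled the case of semisimple Lie groups with a regular complex structure. For solvable Lie algebras there are classifications in low dimensions and in special families, see for instance \cite{AL19,FOU15,FS21,MS11}, and Fusi and Gentili \cite{FG26} obtained a Levi-type decomposition in the $2$-step solvable case. The Fino--Vezzoni conjecture is now known for compact quotients of homogeneous spaces with compact isotropy \cite{Kwo26b}, but this result does not describe the non-K\"ahler SKT spaces.

The purpose of this paper is to prove the SKT version of the fundamental conjecture, with no assumption on the group or on the dimension.

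We call a Hermitian metric \emph{homogeneous} if its holomorphic isometries act transitively. A \emph{Samelson space} is a simply connected Lie group with a left-invariant complex structure which is compatible with some bi-invariant metric. Examples are $\C^k$ and $\C^2\setminus\{0\}=\mathrm{SU}(2)\times\R$. These spaces are SKT, and they are the models for Hermitian manifolds with flat Bismut connection \cite{WYZ20}. Our first result says that they take over the role of the flat factor, and that no other building block is needed.

\begin{maintheorem}\label{mainA}
A simply connected complex manifold admits a homogeneous SKT metric if and only if it is biholomorphic to a product
\[
\sD\times\sX\times\sS\,,
\]
where $\sD$ is a homogeneous bounded domain, $\sX$ is a flag manifold and $\sS$ is a Samelson space.
\end{maintheorem}

Any of the factors may be a point. As in the K\"ahler case, the metric and the group need not respect the product. The information on the group is contained in the following equivariant statement, from which Theorem \ref{mainA} is deduced.

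\begin{maintheorem}\label{mainB}
Let $G$ be a connected Lie group acting transitively and almost effectively by holomorphic isometries on a simply connected SKT manifold $M$. Then there is a $G$-equivariant holomorphic fibre bundle $\pi\colon M\to\sD$ over a homogeneous bounded domain, which is holomorphically trivial. If $F$ is a fibre and $L\subseteq G$ is its stabiliser, then
\begin{enumerate}
\item the Lie algebra of $L$ is of rigid type, and it embeds in a semidirect product $\f c\ltimes\f n$, where $\f c$ is compact and $\f n$ is nilpotent of step at most $2$;
\item there is an $L$-equivariant holomorphic map $F\to\sX\times\C^k$, with $\sX$ a flag manifold, which is a principal bundle for a connected abelian complex Lie group.
\end{enumerate}
\end{maintheorem}

Here a Lie algebra is \emph{of rigid type} if all its adjoint operators have purely imaginary spectrum.

The proof does not use \cite{DN88}, and the SKT condition enters it through potential theory. The first step is to show that a natural domain $\Omega$ in the complexification of $G$ is pseudoconvex. In an SKT manifold the area of a holomorphic disc is a pluriharmonic function of the disc, up to boundary terms; this is the mechanism behind Ivashkovich's extension theorem \cite{Iva04}. It follows that the translates of a disc which leave $\Omega$ form a pluripolar set. This set is also invariant under the real group $G$, hence empty. We then collapse the entire curves of $M$ and identify the quotient by means of Nakajima's theorem on homogeneous hyperbolic manifolds \cite{Nak85}. This reduction is in the spirit of \cite{GMO13,Hir74,KS83}.

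The fibre is controlled by two Liouville-type lemmas for semi-positive pluriclosed forms on $\C^2$. The first one excludes adjoint eigenvalues with non-zero real part, and is an SKT analogue of a theorem of Loeb \cite{Loe85} on invariant plurisubharmonic functions. The second one, combined with \cite{AN22}, prevents the nilpotent directions from twisting over the flag manifold.

\medskip

We next specialise to Lie algebras. Following \cite{FG26}, a Lie algebra with a complex structure $J$ is called \emph{$J$-solvable} if iterating $\f m\mapsto\f m'+J\f m'$ leads to $0$, and ${\rm Rad}(\g,J)$ denotes the largest $J$-solvable ideal of $\g$. A \emph{normal $j$-algebra} is a completely solvable Lie algebra with a complex structure and an exact K\"ahler form.

\begin{maintheorem}\label{mainC}
Let $(\g,J)$ be a Lie algebra admitting an SKT metric. Then $\g$ has a largest $J$-invariant subalgebra $\f l$ of rigid type. This subalgebra contains every $J$-solvable subalgebra, and the simply connected homogeneous space of the pair $(\g,\f l)$ is a homogeneous bounded domain. Moreover,
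\begin{enumerate}
\item if $\g$ is completely solvable, then $\f l={\rm Rad}(\g,J)$ is nilpotent of step at most $2$, and $\g/{\rm Rad}(\g,J)$ is a normal $j$-algebra;
\item if $\g$ is semisimple, then each of its simple factors is compact or of Hermitian type.
\end{enumerate}
\end{maintheorem}

Part (1) was obtained in \cite{FG26} for unimodular $2$-step solvable Lie algebras. In that case the quotient is $\f{aff}(\R)^p$ and the extension splits holomorphically; the splitting fails in step $3$, see Example \ref{inoue}. Part (2) removes the regularity assumption from the corresponding result of \cite{Kwo26a}, where it is also shown that all even-dimensional Lie algebras as in (2) do carry SKT structures.

Finally, we turn to compact quotients. In the next statement the metric is not assumed to be invariant.

\begin{maintheorem}\label{mainD}
Let $G$ be a simply connected Lie group with a left-invariant complex structure, and let $\Gamma$ be a cocompact lattice such that $\Gamma\backslash G$ admits an SKT metric.
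\begin{enumerate}
\item If $G$ is solvable, then it is biholomorphic to $\sD\times\C^k$ for a homogeneous bounded domain $\sD$.
\item The first Bott--Chern class of $\Gamma\backslash G$ vanishes if and only if a finite cover of $\Gamma\backslash G$ is biholomorphic to a nilmanifold of step at most $2$ with an invariant complex structure. In this case $G$ is solvable and of rigid type.
\end{enumerate}
\end{maintheorem}

Hasegawa \cite{Has10} conjectured that simply connected unimodular solvable Lie groups with a left-invariant complex structure are Stein. This is false in general, even for groups with a lattice \cite{Kan26}, and part (1) shows that it is true for SKT solvmanifolds. Part (2) applies whenever the canonical bundle is trivial, a situation analysed in real dimension $6$ in \cite{FOU15}.

\medskip

Section \ref{secprel} sets up the complexified action and lists the results we quote. In Section \ref{secbase} we prove pseudoconvexity and construct the fibration $\pi$. Section \ref{secfibre} deals with the fibre and contains the proofs of Theorems \ref{mainB} and \ref{mainA}. Theorems \ref{mainC} and \ref{mainD} are proved in Section \ref{secappl}.

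\medskip

{\bf Notations.}
\begin{itemize}
\item Manifolds are connected. Lie algebras of Lie groups are denoted by the corresponding gothic letters, and a prime denotes the commutator subalgebra or subgroup.
\item If $\g$ acts holomorphically on $M$, then $X_M$ is the vector field generated by $X\in\g$. For $Z=X+iY\in\g_\C$ we put $Z_M:=X_M+JY_M$.
\item $\mathbb D\subset\C$ is the unit disc. An \emph{entire curve} is a holomorphic map defined on $\C$. Plurisubharmonic functions are allowed to be identically $-\infty$.
\end{itemize}

\section{Preliminaries}\label{secprel}

\subsection{The complexified action}\label{subseccompl}
Let $M$ be a simply connected Hermitian manifold with fundamental form $\omega$, and let $G$ be a connected Lie group acting transitively and almost effectively on $M$ by holomorphic isometries. We may assume that $G$ is simply connected. The stabiliser $K$ of a point $o\in M$ is connected. A Killing field is determined by its $1$-jet at $o$, so $\f k$ acts faithfully on $T_oM$ and $\Ad(K)$ preserves an inner product on $\g$.

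Let $G_\C$ be the simply connected complex Lie group with Lie algebra $\g_\C$, and let $\iota\colon G\to G_\C$ be the natural homomorphism. The complex subalgebra
\[
\f q:=\{Z\in\g_\C\mid Z_M(o)=0\}
\]
satisfies $\g+\f q=\f q+\bar{\f q}=\g_\C$ and $\g\cap\f q=\f k$, and $T_oM=\g_\C/\f q$ as complex vector spaces. Let $Q\subseteq G_\C$ be the corresponding connected Lie subgroup, which need not be closed. Then
\[
\Omega:=\iota(G)\,Q
\]
is a connected open subset of $G_\C$. We also consider $\tilde\Omega:=G\times_KQ$, together with the maps
\[
p\colon\tilde\Omega\to\Omega\,,\quad p[g,a]=\iota(g)a\,,\qquad\qquad \ev\colon\tilde\Omega\to M\,,\quad \ev[g,a]=g\cdot o\,.
\]
This is a version of Snow's map, see \cite[Section 2]{Kan26}.

\begin{lem}\label{lemev}
The map $p$ is a covering, and $\ev$ is holomorphic for the complex structure pulled back by $p$. The differential of $\ev$ sends the lift of the right-invariant vector field generated by $Z\in\g_\C$ to $Z_M$.
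\end{lem}
\begin{proof}
The map $p$ is an equivariant local diffeomorphism between homogeneous spaces of $G\times Q$, hence a covering. Given $[g,a]$, write $Z=X+\Ad_gW$ with $X\in\g$ and $W\in\f q$. The curve $[\exp(tX)g,\exp(tW)a]$ represents the lifted vector, and its image under $\ev$ has velocity $X_M(g\cdot o)=Z_M(g\cdot o)$. This is complex linear in $Z$.
\end{proof}

\begin{defn}
A holomorphic action of a Lie algebra $\f l$ on a complex manifold $F$ is \emph{complete} if the fields $Z_F$, $Z\in\f l_\C$, are generated by a holomorphic action of the simply connected complex Lie group $L_\C$ with Lie algebra $\f l_\C$.
\end{defn}

If $F$ has a transitive complete action, then every tangent vector of $F$ is tangent to an entire curve. In particular, bounded holomorphic functions on $F$ are constant.

An open subset of a complex manifold is called \emph{pseudoconvex} if it is locally Stein. We shall use the following standard facts.

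\begin{lem}\label{lempsh}
\begin{enumerate}
\item Let $\lambda$ be a plurisubharmonic function on a connected open neighbourhood of $x\in G_\C$. If $\lambda(\iota(g)x)=-\infty$ for all $g$ near the identity, then $\lambda\equiv-\infty$.
\item Suppose that $\Omega$ is pseudoconvex. Let $\mathcal N$ be a complex manifold and let $\psi\colon\mathcal N\times\C\to G_\C$ be holomorphic, with $\psi(\mathcal N\times\{0\})\subseteq\Omega$. Let $r(y)\in(0,\infty]$ be the radius of the largest disc centred at $0$ which $\psi(y,\cdot)$ maps into $\Omega$. Then $-\log r$ is plurisubharmonic.
\end{enumerate}
\end{lem}
\begin{proof}
In the chart $Z\mapsto\exp(Z)x$, the first claim says that open subsets of $\R^m$ are not pluripolar in $\C^m$. For the second one, $\psi^{-1}(\Omega)$ is pseudoconvex and $r$ is the distance to its boundary in a fixed complex direction, see \cite[Section 2.6]{Hor90}.
\end{proof}

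\begin{thm}[Nakajima \cite{Nak85}]\label{nakajima}
A Kobayashi hyperbolic complex manifold with a transitive group of biholomorphisms is biholomorphic to a homogeneous Siegel domain, hence to a homogeneous bounded domain.
\end{thm}

Siegel domains are convex. By Grauert's Oka principle \cite{Gra58}, holomorphic principal bundles over them are trivial, and the same holds over $\C$.

\subsection{SKT metrics}
The SKT condition is linear in $\omega$ and is preserved by holomorphic pull-backs. Thus it passes to complex submanifolds and to averages over compact groups of biholomorphisms. For nilpotent Lie algebras we have the following result; see \cite[Proposition 3.1]{EFV12} and \cite[Theorem 1.2, Lemma 3.4]{AN22}.

\begin{thm}[\cite{AN22,EFV12}]\label{nilpotent}
Let $(\f n,J)$ be a nilpotent Lie algebra admitting an SKT metric. Then $\f n$ has step at most $2$, its centre $\f z$ is $J$-invariant, and $[W,JW]\neq0$ for every $W\notin\f z$.
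\end{thm}

On a unimodular Lie algebra, the Chern--Ricci form of any Hermitian metric is given by
\begin{equation}\label{koszul}
\rho=d\sigma\,,\qquad \sigma(X)=\tfrac12\tr(J\ad_X)\,.
\end{equation}
Without unimodularity, $\rho$ is still the differential of a left-invariant $1$-form, see \cite{Kos55} or \cite[Section 2.2]{FG26}. Finally, on a compact quotient $\Gamma\backslash G$, averaging is a projection from all forms to invariant forms which commutes with $d$ and $J$ and preserves positivity \cite{Bel00}. We refer to it as \emph{symmetrisation}.

\section{The fibration over a bounded domain}\label{secbase}

We keep the notation of Subsection \ref{subseccompl}, and from now on we assume that $dd^c\omega=0$.

\subsection{Pseudoconvexity}
The next lemma is the only place in this section where the SKT condition is used.

\begin{lem}\label{lemdiscs}
Let $\psi$ be a holomorphic map from a neighbourhood of $\bar{\mathbb D}$ to $\Omega$. Let $\mathcal V\subset G_\C$ be a ball centred at $e$, relatively compact in a chart, such that $\bar{\mathcal V}\,\psi(\partial\mathbb D)\subseteq\Omega$. Then $\mathcal V\,\psi(\bar{\mathbb D})\subseteq\Omega$.
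\end{lem}
\begin{proof}
The set $\mathcal U:=\{x\in\mathcal V\mid x\psi(\bar{\mathbb D})\subseteq\Omega\}$ is open and contains $e$. Choose a slightly larger ball $\mathcal V_1\supset\bar{\mathcal V}$ and a thin annulus $\mathbb A$ around $\partial\mathbb D$ with $\mathcal V_1\psi(\mathbb A)\subseteq\Omega$, and put $\mathbb D_1:=\mathbb D\cup\mathbb A$. The loop $\psi(\partial\mathbb D)$ is contractible in $\Omega$. Hence the map $(x,t)\mapsto x\psi(t)$ lifts to $\tilde\Omega$ over $\mathcal V_1\times\mathbb A$, and the lift extends uniquely over $\mathcal U\times\mathbb D_1$. Composing with $\ev$ we get a holomorphic map
\[
\varphi\colon(\mathcal V_1\times\mathbb A)\cup(\mathcal U\times\mathbb D_1)\to M\,.
\]
Let $\eta\geq0$ be a smooth function with compact support in $\mathbb D_1$, equal to $1$ near $\bar{\mathbb D}$, and define
\[
\mathcal A(x):=\int_{\{x\}\times\mathbb D_1}\eta\,\varphi^*\omega\,,\qquad x\in\mathcal U\,.
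\]

{\bf Step 1}. The function $\kappa|x|^2-\mathcal A(x)$ is plurisubharmonic on $\mathcal U$ for a large constant $\kappa$. Indeed, $dd^c\mathcal A$ is the integral of $dd^c(\eta\,\varphi^*\omega)$ along the fibres $\mathbb D_1$. Since $dd^c\omega=0$, the integrand is supported in $\mathcal U\times\operatorname{supp}(d\eta)$. But $\varphi$ is defined on all of $\mathcal V_1\times\mathbb A$, so $dd^c\mathcal A$ is the restriction of a smooth form on $\mathcal V_1$. In particular it is bounded.

{\bf Step 2}. If $x_j\in\mathcal U$ converges to $x\in\mathcal V$ and $\mathcal A(x_j)$ is bounded, then $x\in\mathcal U$. By Lelong's inequality in a chart around $o$, and by homogeneity, there are $r_0,c_0>0$ with the following property: a holomorphic disc passing through the centre of a ball of radius $r_0$ in $M$, and with boundary outside the ball, has area at least $c_0$ in that ball. The discs $\varphi(x_j,\bar{\mathbb D})$ are connected and have bounded area, and their boundaries lie in a fixed compact set. They therefore stay in a bounded subset of the complete manifold $M$, hence in $\mathcal C\cdot o$ for some compact set $\mathcal C\subseteq G$. This means that $x_j\psi(\bar{\mathbb D})\subseteq\iota(\mathcal C)Q$. For large $j$ we have $xx_j^{-1}\iota(\mathcal C)\subseteq\Omega$, and so $x\psi(\bar{\mathbb D})\subseteq\Omega Q=\Omega$.

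{\bf Step 3}. By the previous steps, the function equal to $\kappa|x|^2-\mathcal A$ on $\mathcal U$ and to $-\infty$ on $\mathcal V\setminus\mathcal U$ is upper semicontinuous and satisfies the local sub-mean value inequality. It is thus plurisubharmonic on $\mathcal V$, and it is finite at $e$. If there were a point $x\in\mathcal V\setminus\mathcal U$, then $\iota(g)x\in\mathcal V\setminus\mathcal U$ for all $g$ near the identity, because $\iota(G)\Omega=\Omega$. This contradicts Lemma \ref{lempsh}, part (1).
\end{proof}

\begin{prop}\label{pseudoconvex}
The domain $\Omega\subseteq G_\C$ is pseudoconvex.
\end{prop}
\begin{proof}
Let $\mathcal B\subset G_\C$ be a coordinate ball. Consider a family of closed holomorphic discs in $\Omega\cap\mathcal B$ whose boundaries lie in a compact subset of $\Omega\cap\mathcal B$. By the maximum principle, the discs lie in a compact subset of $\mathcal B$. By Lemma \ref{lemdiscs}, they also lie in $\{y\mid\mathcal Vy\subseteq\Omega\}$ for a fixed small ball $\mathcal V$, and the closure of this set is contained in $\Omega$. So $\Omega\cap\mathcal B$ satisfies the continuity principle, which characterises Stein open subsets of $\C^m$.
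\end{proof}

\subsection{Construction of the fibration}
Consider the semigroup $\Sigma:=\{s\in G_\C\mid\Omega s\subseteq\Omega\}$. It is closed, since $s\in\Sigma$ exactly when right multiplication by $s^{-1}$ maps the closed set $G_\C\setminus\Omega$ into itself. Hence $\Sigma\cap\Sigma^{-1}$ is a closed subgroup. The largest complex subspace of its Lie algebra is
\[
\f p:=\{Z\in\g_\C\mid\exp(\C Z)\subseteq\Sigma\}\,,
\]
and this is a complex subalgebra containing $\f q$. We put $\f l:=\g\cap\f p$, and we denote by $P\subseteq G_\C$ and $L\subseteq G$ the connected subgroups corresponding to $\f p$ and $\f l$. Note that $\Omega P=\Omega$ and $K\subseteq L$.

\begin{lem}\label{lementire}
\begin{enumerate}
\item If $f\colon\C\to\Omega$ is holomorphic and $f(0)=e$, then $f'(0)\in\f p$.
\item The subgroups $P$ and $L$ are closed.
\item Every entire curve in $\Omega/P$ is constant.
\end{enumerate}
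\end{lem}
\begin{proof}
Apply Lemma \ref{lempsh}, part (2), to $\psi(y,t)=yf(t)$ with $y\in\Omega$. The radius $r(y)$ is infinite on $\iota(G)$, hence on all of $\Omega$ by part (1) of the same lemma. Thus $f(\C)\subseteq\Sigma$, and $\exp(tf'(0))=\lim_nf(t/n)^n\in\Sigma$ for every $t\in\C$. This proves (1).

Let $Z$ belong to the normaliser of $\f p$ in $\g_\C$, and write $Z=X+W$ with $X\in\g$ and $W\in\f q$. Then $X$ normalises $\f p$ too, so $\exp Z\in\exp(X)P\subseteq\Omega$. The same holds for all complex multiples of $Z$, and (1) gives $Z\in\f p$. Therefore $P$ and $L$ are the identity components of the normalisers of $\f p$ in $G_\C$ and in $G$, which proves (2).

An entire curve in $\Omega/P$ lifts to an entire curve $f$ in the principal $P$-bundle $\Omega$. If $f(t_0)=\iota(g)a$ with $a\in Q$, we apply (1) to $\iota(g)^{-1}f(t_0+t)a^{-1}$ and find that the original curve has zero derivative at $t_0$. This proves (3).
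\end{proof}

We set $\sD:=G/L$. The natural map $\sD\to\Omega/P$ is a local diffeomorphism, and we use it to give $\sD$ a $G$-invariant complex structure. The projection $\pi\colon M\to\sD$ is holomorphic, because its differential at $o$ is $\g_\C/\f q\to\g_\C/\f p$.

\begin{lem}\label{lemcompact}
The group $L$ preserves a Hermitian product on $T_{\pi(o)}\sD=\g_\C/\f p$.
\end{lem}
\begin{proof}
Let $r(Z)$ be the radius of the largest disc centred at $0$ on which $\exp(tZ)\in\Omega$, and let $\lambda:=-\log r$. By Lemma \ref{lempsh} this function is plurisubharmonic on $\g_\C$. It is $\Ad(L)$-invariant, since $\Omega$ is invariant under conjugation by $\iota(L)$, and it satisfies
\begin{equation}\label{loggrowth}
\lambda(Z)\leq\log|Z|+\mathrm{const}\,.
\end{equation}
By Lemma \ref{lementire}, $\lambda(Z)=-\infty$ if and only if $Z\in\f p$. Let $\f i$ be the largest ideal of $\g$ contained in $\f l$. Since $\exp(Z+W)\in\exp(Z)P$ for $W\in\f i_\C$, the function $\lambda$ descends to $\g_\C/\f i_\C$.

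Fix $X\in\f l$. If $Z$ is a generalised eigenvector of $\ad_X$ whose eigenvalue has non-zero real part, then $0$ lies in the closure of $\Ad(L)Z$, so $Z\in\f p$ by \eqref{loggrowth}. The subalgebra generated by all such vectors is an ideal of $\g_\C$ which is stable under conjugation. It is thus contained in $\f i_\C$. Consequently, on $\g_\C/\f i_\C$ the Jordan decomposition $\ad_X=X_s+X_n$ has a semisimple part with imaginary eigenvalues, and the closure $T$ of $\exp(\R X_s)$ is a compact torus. For $Z\in\g_\C/\f i_\C$, consider the subharmonic function
\[
m(z):=\max_{\tau\in T}\lambda(\tau e^{zX_n}Z)\,,\qquad z\in\C\,.
\]
It is invariant under real translations, by the $\Ad(L)$-invariance of $\lambda$, and so it is a convex function of $\operatorname{Im}z$. By \eqref{loggrowth} it grows at most logarithmically, hence it is constant. If $Z$ is small, then $m(0)<0$, and therefore $r(e^{zX_n}Z)>1$ for all $z\in\C$. So $z\mapsto\exp(e^{zX_n}Z)P$ is an entire curve in $\Omega/P$, and it is constant by Lemma \ref{lementire}. Differentiating at $Z=0$, we see that $X_n$ acts trivially on $\g_\C/\f p$.

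We have shown that the image of $\f l$ in $\f{gl}(\g_\C/\f p)$ consists of semisimple endomorphisms with imaginary eigenvalues. Having no non-zero nilpotent elements, this linear Lie algebra is the sum of its centre and a compact semisimple ideal. It follows that it generates a relatively compact group.
\end{proof}

\begin{thm}\label{fibration}
The manifold $\sD$ is biholomorphic to a homogeneous bounded domain, and $\pi\colon M\to\sD$ is a holomorphically trivial fibre bundle. The fibre $F=L\cdot o$ is simply connected, and the action of $\f l$ on $F$ is complete.
\end{thm}
\begin{proof}
By Lemma \ref{lemcompact}, $\sD$ has a $G$-invariant Hermitian metric, which is complete. Suppose that $\sD$ is not hyperbolic. Brody's reparametrisation lemma \cite{Bro78} then gives holomorphic maps from discs of radii tending to infinity into $\sD$, whose derivatives are locally uniformly bounded and have norm $1$ at the origin. Translating by $G$, we may assume that they all send $0$ to $\pi(o)$. A subsequence converges to a non-constant entire curve, against Lemma \ref{lementire}. So $\sD$ is hyperbolic and Theorem \ref{nakajima} applies.

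The right action of $P$ on $\Omega$ lifts to a holomorphic action of its universal cover $\tilde P$ on $\tilde\Omega$, which commutes with $G$. The fibres of the holomorphic submersion $\pi\circ\ev$ are connected and the orbits of $\tilde P$ are open in them, so orbits and fibres coincide. The stabiliser of a point lies in the central subgroup $\ker(\tilde P\to P)$, and it does not depend on the point because $G\times\tilde P$ is transitive. Hence $\tilde\Omega\to\sD$ is a holomorphic principal bundle for a covering group $\hat P$ of $P$, and $\tilde\Omega\simeq\sD\times\hat P$ by Grauert's theorem. The fibres of $\ev$ are the orbits of the connected subgroup $\hat Q\subseteq\hat P$ with Lie algebra $\f q$. Thus $\hat Q$ is closed and
\[
M\simeq\sD\times F\,,\qquad F\simeq\hat P/\hat Q\,.
\]
In particular $F$ is simply connected. If we identify $\hat P$ with its orbit through $[e,e]$, Lemma \ref{lemev} shows that the left action of $\hat P$ on $F$ generates the fields $Z_M|_F$, $Z\in\f p$. Since $\f l_\C\subseteq\f p$, the action of $\f l$ is complete.
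\end{proof}

\section{The structure of the fibre}\label{secfibre}

\subsection{Two Liouville-type lemmas}
Completeness provides many holomorphic maps $\C^2\to F$, along which we pull back $\omega$. We use coordinates $z=x+iy$ and $w=u+iv$ on $\C^2$, and the operators $\nabla$, $\dv$ and $\Delta$ refer to the variables $(x,y)$. A semi-positive $(1,1)$-form can be written as
\[
\phi=i\big(a\,dz\wedge d\bar z+b\,dw\wedge d\bar w+(c_2+ic_1)\,dz\wedge d\bar w+(c_2-ic_1)\,dw\wedge d\bar z\big)\,,
\]
where $a,b\geq0$ and the real vector $c=(c_1,c_2)$ satisfies $|c|^2\leq ab$. In the next two lemmas, $\phi$ is smooth, semi-positive and $dd^c$-closed, and its coefficients do not depend on $u$. The equation $dd^c\phi=0$ then reads
\begin{equation}\label{pde}
a_{vv}+\Delta b-2\dv c_v=0\,.
\end{equation}

\begin{lem}\label{liouville1}
Suppose that $\phi$ is invariant under $\delta(z,w)=(z+\tau,e^\tau w)$ for some $\tau>0$. Then $b(0,0)=0$.
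\end{lem}
\begin{proof}
For a continuous function $\Psi(x,y,v)$ on $\R^3$, define the distribution
\[
\mathcal L\Psi:=\big(a\Psi_{vv}+b\Delta\Psi-2c\cdot\nabla\Psi_v\big)\,dx\,dy\,dv\,.
\]
Up to a positive constant, its density is that of $\phi\wedge i\partial\bar\partial\Psi$. Hence $\mathcal L\Psi$ is a positive measure if $\Psi$ is plurisubharmonic on $\C^2$. If $\Psi$ has compact support, then $\int\mathcal L\Psi=0$ by \eqref{pde}.

The invariance of $\phi$ gives $a\circ\delta=a$, $b\circ\delta=e^{-2\tau}b$ and $c\circ\delta=e^{-\tau}c$, so that $\delta^*\mathcal L\Psi=\mathcal L(e^{-\tau}\Psi\circ\delta)$. Suppose that $\Psi\circ\delta=e^\tau\Psi$ and that the support of $\Psi$ is compact modulo $\delta$. Then $\mathcal L\Psi$ descends to $\R^3/\langle\delta\rangle$. Choosing a smooth compactly supported function $\eta(x)$ with $\sum_j\eta(x+j\tau)=1$, we obtain
\begin{equation}\label{masszero}
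\int_{\R^3/\langle\delta\rangle}\mathcal L\Psi=\int_{\R^3}\mathcal L(\eta\Psi)=0\,.
\end{equation}

Let $h:=e^x\cos(y/2)$ for $|y|\leq\pi$, and $h:=0$ elsewhere. This function is subharmonic, and $\Delta h=\frac34h$ where $h>0$. For $R>0$, the function $\Psi_R:=\max(Rh,|v|)$ is plurisubharmonic. The difference $\Psi_R-|v|$ is supported in $\{|y|\leq\pi,\ |v|\leq Re^x\}$, and \eqref{masszero} applies to it. So the positive measures $\mathcal L\Psi_R$ and $\mathcal L|v|$ have the same mass on $\{0\leq x<\tau,\ |y|\leq\pi\}$. The second measure is concentrated on $\{v=0\}$, with density $2a$. Keeping only the part of the first one where $|v|<Rh$, we get
\[
\frac{3R}{4}\int_{\{0\leq x<\tau,\ |v|<Rh\}}hb\,dx\,dy\,dv\leq2\int_0^\tau\!\!\int_{-\pi}^{\pi}a(x,y,0)\,dy\,dx\,.
\]
The integral on the left increases with $R$, while the right-hand side is fixed. Letting $R\to\infty$, we conclude that $b=0$ wherever $h>0$.
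\end{proof}

\begin{lem}\label{liouville2}
Suppose that $b$, $c$ and $a$ are polynomials in $v$ of degrees at most $k$, $k+1$ and $k+2$ respectively, for some $k\geq0$. Let $b_0(z)$, $c_0(z)$ and $a_0(z)$ be the coefficients of these powers of $v$. If $b_0>0$ on $\C$, then $a_0=0$.
\end{lem}
\begin{proof}
We have $|c_0|^2\leq a_0b_0$. Put $\mu:=\nabla\log b_0$, $\nu:=(k+1)c_0/b_0$ and $\xi:=\mu-2\nu$. The coefficient of $v^k$ in \eqref{pde} gives $\dv(b_0\xi)=-(k+1)(k+2)a_0$. Since $|\nu|^2\leq(k+1)^2a_0/b_0$, we find
\[
f:=-\dv\xi=|\mu|^2-2\mu\cdot\nu+(k+1)(k+2)\frac{a_0}{b_0}\geq|\mu-\nu|^2+(k+1)\frac{a_0}{b_0}\geq0\,.
\]
In particular $|\xi|^2\leq2|\mu-\nu|^2+2|\nu|^2\leq2(k+1)f$. For a compactly supported smooth function $\eta$ on $\C$ we have $\int\eta^2f=2\int\eta\,\nabla\eta\cdot\xi$, and the Cauchy--Schwarz inequality yields
\[
\int_\C\eta^2f\leq8(k+1)\int_\C|\nabla\eta|^2\,.
\]
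With logarithmic cut-offs, we can take $\eta=1$ on any given disc and make the right-hand side arbitrarily small. Hence $f=0$, and so $a_0=0$.
\end{proof}

The first lemma has the following consequence for the subalgebra $\f l$ of Theorem \ref{fibration}.

\begin{prop}\label{rigid}
The Lie algebra $\f l$ is of rigid type.
\end{prop}
\begin{proof}
Otherwise there is $X\in\f l$ such that $\ad_X|_{\f l}$ has an eigenvalue $1+i\beta$ with $\beta\in\R$. Choose $\tau>0$ with $\tau\beta\in2\pi\Z$. Then there is a non-zero $W\in\f l$ with $\Ad(\exp\tau X)W=e^\tau W$. Using the action of $L_\C$, define
\[
\Phi\colon\C^2\to F\,,\qquad\Phi(z,w):=\exp(wW)\exp(zX)\cdot o\,.
\]
We have $\Phi(z,w+s)=\exp(sW)\cdot\Phi(z,w)$ for $s\in\R$, and $\Phi\circ\delta=\exp(\tau X)\cdot\Phi$. Since $L$ preserves $\omega$, Lemma \ref{liouville1} applies to $\Phi^*\omega$ and gives $W_M(o)=0$. Thus $W\in\f k$, and $\ad_W$ is semisimple. On the other hand $\ad_W$ is conjugate to $e^\tau\ad_W$, so it is nilpotent. Hence $W$ is central, which contradicts $\Ad(\exp\tau X)W=e^\tau W$.
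\end{proof}

\subsection{The action of the nilradical}\label{subsecnil}
Among the $L$-invariant SKT metrics on $F$, we choose one whose group of holomorphic isometries has the largest dimension, and we let $H$ be the identity component of this group. It contains the image of $L$, and it acts effectively and properly, with compact connected stabiliser $H_o$. Bounded holomorphic functions on $F$ are constant, so the domain which Theorem \ref{fibration} attaches to the pair $(F,H)$ is a point. Therefore the action of $\h$ on $F$ is complete, and $\h$ is of rigid type by Proposition \ref{rigid}. In this subsection, $\f q\subseteq\h_\C$ and $Q\subseteq H_\C$ refer to the pair $(F,H)$.

\begin{prop}\label{flag}
Let $N$ be the nilradical of $H$. Then $\h=\f c\ltimes\f n$, where $\ad$ maps $\f c$ isomorphically onto the Lie algebra of a compact connected group $C\subseteq{\rm Aut}(\h)$. The group $N$ acts freely and properly on $F$, and its orbits are the fibres of an $H$-equivariant holomorphic submersion onto a flag manifold $\sX$.
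\end{prop}
\begin{proof}
Let $\mathbf H\subseteq{\rm Aut}(\h_\C)$ be the Zariski closure of $\Ad(H_\C)$. It is a connected algebraic group defined over $\R$, and $\mathbf H'\subseteq\Ad(H_\C)$ by Chevalley's theorem on commutator subalgebras. Since $\h$ is of rigid type, its Levi subalgebra is compact and $H$ acts on each composition factor of $\h$ through a relatively compact group. The Levi decomposition \cite{Mos56} of $\mathbf H$ over $\R$ therefore has the form
\[
\mathbf H=\mathbf C\ltimes\mathbf U\,,
\]
where $\mathbf U$ is the unipotent radical and $\mathbf C$ is the complexification of a compact connected group $C\subseteq{\rm Aut}(\h)$. Let $\varpi\colon\h_\C\to\f c_\C$ be the composition of $\ad$ with the projection. Let $\mathbf Q$ be the Zariski closure of $\Ad(Q)$, which stabilises $\f q$, and let $\mathbf R$ be its image in $\mathbf C$, with Lie algebra $\f r\supseteq\varpi(\f q)$.

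{\bf Step 1}. The subgroup $\mathbf R$ is parabolic. From $\f q+\bar{\f q}=\h_\C$ we get $\f r+\bar{\f r}\supseteq\varpi(\h_\C)\supseteq\f c'_\C$. The image of $\mathbf R$ in $\mathbf C/\mathbf C'$ is a subtorus of the complexification of a compact torus, so it is stable under conjugation. Its Lie algebra thus contains the images of both $\f q$ and $\bar{\f q}$, and by Zariski density this subtorus is all of $\mathbf C/\mathbf C'$. Hence $\f r+\bar{\f r}=\f c_\C$, that is, $\f c+\f r=\f c_\C$. So the compact group $C$ has an open orbit in $\sX:=\mathbf C/\mathbf R$. It follows that $\sX$ is compact and that $\mathbf R$ is parabolic. In particular $C_0:=C\cap\mathbf R$ is connected and contains the centre of $C$, and its complexification $\mathbf C_0$ is a Levi subgroup of $\mathbf R$.

{\bf Step 2}. We may choose $o$ so that $C_0$ stabilises $\f q$. The kernel of $\mathbf Q\to\mathbf R$ is unipotent, so $\mathbf Q$ contains a reductive subgroup which maps isomorphically onto $\mathbf C_0$. This is a Levi subgroup of $\mathbf C_0\ltimes\mathbf U$, hence it equals $s\mathbf C_0s^{-1}$ for some $s\in\mathbf U$ \cite{Mos56}. The reductive group $\mathbf C_0$ acts trivially on $\mathbf U/(\mathbf U\cap\mathbf H')$, so its centraliser in $\mathbf U$ maps onto this quotient. We can therefore take $s\in\mathbf U\cap\mathbf H'$, and then $s=\Ad_x$ with $x\in H_\C$. Now replace $o$ by $x^{-1}\cdot o$, which is possible by completeness. This replaces $\mathbf Q$ by $s^{-1}\mathbf Qs\supseteq\mathbf C_0$ and does not change $\mathbf R$.

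{\bf Step 3}. We have $C_0\subseteq\Ad(H_o)$. Indeed, $C_0$ consists of automorphisms of $\h$ which preserve $\f q$ and $\h_o=\h\cap\f q$. As $F$ is simply connected, $C_0$ acts on $F$ by biholomorphisms which fix $o$, normalise $H$ and induce the given automorphisms of $\h$. Averaging the metric over $C_0$ gives an SKT metric invariant under both $H$ and $C_0$. By the maximality of $\dim H$, the group $C_0$ acts through $H_o$.

{\bf Step 4}. By Step 3, $\ad(\h)$ contains $\f c'+\f c_0=\f c$, and $\varpi(\h_o)=\f c_0$. The kernel of $\varpi|_\h$ is the set of $\ad$-nilpotent elements of $\h$, so it is the nilradical $\f n$. The subalgebra $\ad^{-1}(\f c)$ has an invariant inner product, so the centre of $\h$ has a complementary ideal in it. Identifying this ideal with $\f c$, we obtain $\h=\f c\ltimes\f n$.

The homomorphism $H\to C$ induces a submersion $F\to C/C_0=\sX$, which is holomorphic because $\varpi(\f q)\subseteq\f r$. Its fibres are connected, since $\sX$ is simply connected. As $\varpi^{-1}(\f c_0)\cap\h=\h_o+\f n$, they are the orbits of $N$. Finally, $N$ is closed in $H$, so it acts properly. Its unique maximal compact subgroup is a torus which is normal in $H$, hence central. A central element with a fixed point acts trivially on $F$, so $N$ acts freely.
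\end{proof}

For each $x\in F$, the orbit map $N\to N\cdot x$ endows $N$ with a left-invariant SKT structure. The corresponding complex structure $J_x$ on $\f n$ depends smoothly on $x$, and it is characterised by
\[
(J_xW)_F(x)=JW_F(x)\,,\qquad W\in\f n\,.
\]
By Theorem \ref{nilpotent}, $\f n$ has step at most $2$ and its centre $\f z$ is invariant under every $J_x$.

\begin{prop}\label{constant}
The complex structures induced by $J_x$ on $\f z$ and on $\f n/\f z$ do not depend on $x$.
\end{prop}
\begin{proof}
Every tangent vector of $F$ is tangent to an entire curve $\gamma\colon\C\to F$, so it is enough to differentiate along such curves. In this proof we write $J=J_{\gamma(z)}$, and a dot denotes the derivative with respect to $\operatorname{Re}z$. Fix a non-zero $W\in\f n$, and consider
\[
\Phi(z,w):=\exp(wW)\cdot\gamma(z)\,,\qquad Y:=vJW+\frac{v^2}{2}J[W,JW]\,.
\]
Since $\f n'\subseteq\f z=J\f z$, the Baker--Campbell--Hausdorff formula gives $\exp(ivW)=\exp(Y)\exp(-Y-iJY)$, and the last factor fixes $\gamma(z)$. Hence $\Phi(z,w)=\exp(uW)\exp(Y)\cdot\gamma(z)$. The holomorphic isometry $(\exp(uW)\exp Y)^{-1}$ sends the vectors $\dot\Phi$ and $\partial_u\Phi$ to the following vectors at $\gamma(z)$:
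\begin{equation}\label{vectors}
\dot\gamma+\big(\dot Y-\tfrac12[Y,\dot Y]\big)_F\qquad\text{and}\qquad\big(W+v[W,JW]\big)_F\,.
\end{equation}
Up to a common constant factor, the coefficients $a$ and $b$ of $\Phi^*\omega$ are the squared norms of these vectors, and $c$ is given by their Hermitian product.

Suppose first that $W\in\f z$. Then $Y\in\f z$, and the vectors \eqref{vectors} are $\dot\gamma+v(\dot JW)_F$ and $W_F\neq0$. Lemma \ref{liouville2} with $k=0$ gives $\dot JW=0$. So $J|_{\f z}$ is constant.

Now let $W\notin\f z$, and introduce the bilinear map
\[
\Theta\colon\f n\times\f n\to\f z\,,\qquad\Theta(W_1,W_2):=J[W_1,W_2]-[JW_1,W_2]\,.
\]
The second vector in \eqref{vectors} has degree $1$ in $v$, and its leading coefficient is nowhere zero by Theorem \ref{nilpotent}. The first one has degree at most $2$ and, as $J|_{\f z}$ is constant, the coefficient of $v^2$ is $\frac12\Theta(W,\dot JW)_F$. Lemma \ref{liouville2} with $k=2$ gives
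\begin{equation}\label{quadratic}
\Theta(W,\dot JW)=0\,,
\end{equation}
and this identity is trivially true for $W\in\f z$. On the other hand, differentiating the integrability condition
\[
[JW_1,JW_2]-[W_1,W_2]=J\big([JW_1,W_2]+[W_1,JW_2]\big)\,,
\]
and using again that $J|_{\f z}$ is constant, we get $\Theta(W_1,\dot JW_2)=\Theta(W_2,\dot JW_1)$. Polarising \eqref{quadratic} now yields $\Theta(W_1,\dot JW_2)=0$ for all $W_1,W_2\in\f n$. For $W_1=\dot JW_2$ this reads $[W_1,JW_1]=0$, so $\dot JW_2\in\f z$ by Theorem \ref{nilpotent}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainB}]
The bundle $\pi$ is given by Theorem \ref{fibration}, and $\f l$ is of rigid type by Proposition \ref{rigid}. By Lemma \ref{lemcompact}, the actions on $F$ and on $T_{\pi(o)}\sD$ define a homomorphism $\f l\to\h\oplus\f u(d)$, where $d=\dim_\C\sD$. An element of the kernel lies in $\f k$ and acts trivially on $T_oF$ and on $T_oM/T_oF$. Being skew-symmetric on $T_oM$, it is zero. Since $\h\oplus\f u(d)=(\f c\oplus\f u(d))\ltimes\f n$, this proves (1).

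Let $A$ be the centre of $N$. The quotient $V:=N/A$ is a connected abelian unipotent linear group, hence a vector group, and $A$ is connected. By Proposition \ref{constant}, $A$ is a complex Lie group acting holomorphically on $F$, and $V\simeq\C^k$ acts holomorphically on $F/A$. Both actions are free and proper. So $F\to F/A$ and $F/A\to\sX$ are $H$-equivariant holomorphic maps which are principal bundles for $A$ and $V$ respectively. The second bundle is trivial, because $H^1(\sX,\mathcal O)=0$. This proves (2).
\end{proof}

\subsection{Samelson spaces}
It remains to determine which principal bundles occur. We use the description of the quadratic relations in the cohomology of a flag manifold, as was done in the compact case in \cite{FGV19}.

\begin{prop}\label{samelson}
Let $E\to\sX$ be a holomorphic principal bundle over a flag manifold, with connected abelian structure group $A$. Suppose that $E$ is simply connected and has an $A$-invariant SKT metric. Then $E$ is biholomorphic to the product of a flag manifold and a Samelson space.
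\end{prop}
\begin{proof}
Write $A=\f a/\Lambda$ and $\sX=S/S_0$, where $S$ is compact, semisimple and simply connected, and let $T\subseteq S_0$ be a maximal torus of $S$. Since $H^1(\sX,\mathcal O)=0$, the exponential sequence shows that $E$ is determined by its Chern class in
\[
H^2(\sX,\Lambda)\simeq{\rm Hom}(\pi_1(S_0),\Lambda)\simeq{\rm Hom}(S_0,A)\,.
\]
Every homomorphism $S_0\to A$ extends holomorphically to the parabolic subgroup defining $\sX$, and so it defines a holomorphic principal $A$-bundle. Hence $E\simeq S\times_{S_0}A$ for some $\chi\colon S_0\to A$. In particular $S\times A$ acts holomorphically and transitively on $E$, and after averaging we may assume that it preserves the SKT metric.

The metric induces a fixed Hermitian product on $\f a$, and the orthogonal complement of the fibres is an $S$-invariant connection. In a unitary basis of $\f a$, the connection is given by $(1,0)$-forms $\theta^j$, and
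\[
\omega=\omega_{\sX}+\frac i2\sum_j\theta^j\wedge\bar\theta^j\,,
\]
where $\omega_{\sX}$ is pulled back from $\sX$. The curvature forms $d\theta^j$ are invariant $2$-forms on a flag manifold, so they have type $(1,1)$. Therefore
\[
0=\partial\bar\partial\omega=\partial\bar\partial\omega_{\sX}+\frac i2\sum_jd\theta^j\wedge d\bar\theta^j\,,
\]
and $\sum_jd\theta^j\wedge d\bar\theta^j$ is exact on $\sX$. Up to a constant, its pull-back to $S/T$ represents the characteristic class of $S\to S/T$ associated with the quadratic form $|d\chi|^2$ on $\f t$. By Borel's theorem \cite{Bor53}, the kernel of ${\rm Sym}(\f t^*)\to H^*(S/T,\R)$ is the ideal generated by the Weyl-invariant polynomials of positive degree. There are no linear invariants, so $|d\chi|^2$ is Weyl-invariant.

It follows that $S=S_1\times S_2$ and $T=T_1\times T_2$, where $d\chi$ vanishes on $\f t_1$ and $|d\chi|^2$ agrees on $\f t_2$ with an $\Ad$-invariant inner product of $\f s_2$. Accordingly $S_0=(S_0\cap S_1)\times(S_0\cap S_2)$. The homomorphism $\chi$ is trivial on the first factor. The second factor is $T_2$, because $d\chi$ kills commutators and is injective on $\f t_2$. Thus
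\[
E\simeq S_1/(S_0\cap S_1)\times E_2\,,\qquad E_2:=S_2\times_{T_2}A\,.
\]

Let $\f b$ be the orthogonal complement of $d\chi(\f t_2)$ in $\f a$. The group $S_2\times\f b$ acts holomorphically and transitively on $E_2$ with discrete stabilisers. Since $E_2$ is simply connected, we can identify it with this group, endowed with a left-invariant complex structure $J$. The inner products on $\f s_2$ and $\f b$ define a bi-invariant metric, and we check that it is compatible with $J$. The subspace $\f t_2\oplus\f b$ is identified isometrically and complex linearly with $\f a$, so $J$ is orthogonal on it. Moreover $J$ commutes with $\Ad(T_2)$, because right translations by $T_2$ are part of the action of $A$. The root planes are pairwise inequivalent real representations of $T_2$, so $J$ preserves each of them and acts on it as a rotation. Hence $E_2$ is a Samelson space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainA}]
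Suppose that $M$ has a homogeneous SKT metric. By Theorem \ref{mainB} and its proof, $M\simeq\sD\times F$, where $F\to\sX\times\C^k$ is a holomorphic principal $A$-bundle with an $A$-invariant SKT metric. Since $H^1(\sX\times\C^k,\mathcal O)=0$, this bundle is determined by its Chern class. Hence $F\simeq E\times\C^k$, where $E$ is the restriction of the bundle to $\sX\times\{0\}$. Proposition \ref{samelson} applies to $E$, and the product of a Samelson space with $\C^k$ is a Samelson space.

Conversely, $\sD$ and $\sX$ have homogeneous K\"ahler metrics. For a compatible bi-invariant metric on a Samelson space, $d^c\omega$ is up to sign the Cartan $3$-form, which is closed. The product metric is thus homogeneous and SKT.
\end{proof}

\section{SKT Lie algebras and compact quotients}\label{secappl}

In this section $M=G$ is a simply connected Lie group with a left-invariant SKT structure. Then $K$ is trivial, $\f q=\g^{0,1}$, the fibre $F$ is the subgroup $L$, and $\f l$ is $J$-invariant.

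\subsection{The structure of SKT Lie algebras}
We need two classical facts on a connected Lie group acting effectively and transitively on a bounded domain by biholomorphisms. If the group is unimodular, then it is semisimple \cite{Han57}. If it is semisimple, then its simple factors are of Hermitian type and the domain is the associated symmetric space \cite{Bor54,Kos55}.

\begin{proof}[Proof of Theorem \ref{mainC}]
By Theorem \ref{mainB}, $\f l$ is of rigid type and $G/L=\sD$ is a homogeneous bounded domain. Let $\f m\subseteq\g$ be a $J$-invariant subalgebra, with simply connected group $G_{\f m}$. If all bounded holomorphic functions on $G_{\f m}$ are constant, then so is the map $G_{\f m}\to G\to\sD$, and hence $\f m\subseteq\f l$. We verify this condition in the two relevant cases.

Let $\f m$ be of rigid type, and apply Theorem \ref{fibration} to the SKT group $G_{\f m}$. The quotient of $G_{\f m}$ which acts effectively on the resulting domain is of rigid type. It is therefore unimodular, hence semisimple, and a semisimple group of rigid type is compact. So the domain is a point, the action of $\f m$ on $G_{\f m}$ is complete, and the condition holds.

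Let $\f m$ be $J$-solvable. By induction on the dimension, a bounded holomorphic function on $G_{\f m}$ is constant on the cosets of the normal subgroup with Lie algebra $\f m'+J\f m'$. It then descends to the quotient, which is a complex vector space, and so it is constant.

Suppose now that $\g$ is completely solvable. By Lemma \ref{lemcompact}, the elements of $\f l$ act on $\g/\f l$ by skew-symmetric operators. Their eigenvalues are real, so these operators vanish and $\f l$ is an ideal. Being both completely solvable and of rigid type, $\f l$ is nilpotent. By Theorem \ref{nilpotent} it has step at most $2$ and $\f l'+J\f l'$ is central in it. Hence $\f l$ is $J$-solvable, and $\f l={\rm Rad}(\g,J)$. The completely solvable group $G/L$ acts simply transitively on $\sD$. The Bergman form of $\sD$ is a left-invariant K\"ahler form and a negative multiple of its Ricci form, so it is the differential of a left-invariant $1$-form. This proves (1).

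Finally, let $\g$ be semisimple, and let $\f i\subseteq\f l$ be the kernel of its action on $\sD$. The ideal $\f i$ is semisimple and of rigid type, hence compact. The simple factors of $\g/\f i$ are of Hermitian type by the second fact recalled above. This proves (2).
\end{proof}

In part (1), the extension cannot in general be replaced by a $J$-invariant semidirect product.

\begin{es}\label{inoue}
Consider the Lie algebra of the Inoue surfaces of type $S^+$, with the following brackets and integrable complex structure:
\[
[e_1,e_2]=e_2\,,\quad[e_1,e_3]=-e_3\,,\quad[e_2,e_3]=e_4\,,\qquad Je_1=e_2+e_4\,,\quad Je_4=e_3\,.
\]
It is $3$-step completely solvable. Since it is unimodular of dimension $4$, every Hermitian metric on it is SKT. We have ${\rm Rad}(\g,J)=\langle e_3,e_4\rangle$, with quotient $\f{aff}(\R)$. The subalgebras complementary to this ideal are $\langle e_1+\alpha e_3+\beta e_4,\ e_2-\alpha e_4\rangle$ with $\alpha,\beta\in\R$. None of them is $J$-invariant, because $J(e_1+\alpha e_3+\beta e_4)=e_2+\beta e_3+(1-\alpha)e_4$.
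\end{es}

\subsection{Chern--Ricci flatness and compact quotients}
Part (2) of Theorem \ref{mainD} rests on the following result, in which $H$ and $N$ are the groups of Subsection \ref{subsecnil}.

\begin{prop}\label{ricciflat}
Let $\g$ be a unimodular SKT Lie algebra with $\rho=0$. Then $F=G$, and $N$ acts simply transitively on $G$. In particular $G\subseteq H=N\rtimes H_o$, and $\g$ is solvable and of rigid type.
\end{prop}
\begin{proof}
Let $\Pi=\frac12({\rm Id}+iJ)$ be the projection of $\g_\C$ onto $\f q$ along $\bar{\f q}$, and consider the holomorphic function
\[
f(x):=\det\big(\Pi\Ad_x|_{\f q}\big)\,,\qquad x\in G_\C\,.
\]
It satisfies $f(\bar axb)=f(\bar a)f(x)f(b)$ for $\bar a\in\bar Q$ and $b\in Q$. By unimodularity and \eqref{koszul}, its differential at the identity is $Z\mapsto\tr(\Pi\ad_Z)=i\sigma(Z)$. Since $d\sigma=0$, there is a character of $G_\C$ with the same differential. This character agrees with $f$ on $Q$ and on $\bar Q$, hence on the open set $\bar QQ$, hence everywhere. So $f$ has no zeros.

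The inequality $f(\bar x^{-1}x)\neq0$ says that $\Ad_x\f q$ is transverse to its conjugate, that is, $\g+\Ad_x\f q=\g_\C$. Thus all double cosets $\iota(G)xQ$ are open, and $\Omega=G_\C$. It follows that $\f l=\g$, so $F=G$ and $\g$ is of rigid type.

Consider now the principal bundles $F\to F/A\to\sX$ from the proof of Theorem \ref{mainB}. Complex volume elements on $\f z$ and $\f n/\f z$ give a holomorphic trivialisation of the relative canonical bundle of $F\to\sX$. Its modulus is $H$-invariant, because $H$ acts on $\f z$ and on $\f n/\f z$ through the compact group $C$. Together with the $C$-invariant volume form of $\sX$, it defines an $H$-invariant volume form on $G$, which is in particular left-invariant. Hence $\rho$ is the pull-back of the invariant Ricci form of $\sX$, which is positive. As $\rho=0$, the manifold $\sX$ is a point, and $N$ is simply transitive by Proposition \ref{flag}.

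Finally, $G$ is diffeomorphic to a simply connected nilpotent group, so it is contractible. Its Levi factor is compact, and must therefore be trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainD}]
The group $G$ is unimodular, and by symmetrisation it has a left-invariant SKT metric. If $G$ is solvable, then it is contractible. In the decomposition of Theorem \ref{mainA}, the flag manifold is then a point and the Samelson space is abelian. This proves (1).

Suppose that the first Bott--Chern class of $\Gamma\backslash G$ vanishes. Then $\rho=dd^cf$ for a function $f$ on $\Gamma\backslash G$, and symmetrisation gives $\rho=0$. By Proposition \ref{ricciflat}, $G$ is solvable and of rigid type, and $\Gamma$ is a cocompact lattice in $N\rtimes H_o$. Here $N$ is simply connected and nilpotent of step at most $2$, and $H_o$ is a compact group of automorphisms of $N$. By Auslander's generalisation of the first Bieberbach theorem \cite{Aus60}, $\Gamma_0:=\Gamma\cap N$ is a lattice in $N$ and has finite index in $\Gamma$. Since $N$ acts holomorphically and simply transitively on $G$, the finite cover $\Gamma_0\backslash G$ is biholomorphic to the nilmanifold $\Gamma_0\backslash N$ with the invariant complex structure $J_o$.

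Conversely, a nilmanifold with an invariant complex structure has trivial canonical bundle \cite{BDV09}. The vanishing of the first Bott--Chern class descends along a finite covering, by averaging a potential over the fibres.
\end{proof}

\end{document}
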